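# On the completeness of separated gravitational waves on Kerr–NUT–(A)dS spacetimes

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that separation of variables locally accounts for all gravitational perturbations of a Kerr–NUT–(A)dS spacetime of any dimension $D\ge4$. First, we reduce the spin-2 equation of arbitrary mass to uncoupled second-order ordinary differential equations. These contain two polarization parameters subject to one divisibility condition. Next, in the massless case, we show that suitable solutions of this condition carry all $D(D-3)/2$ polarizations of the graviton. Finally, we prove that near every regular point each smooth solution of the linearized Einstein equations is, up to gauge, a $C^\infty$ limit of finite sums of separated solutions.

## I. Introduction

Since the work of Carter [1] and Teukolsky [2], separation of variables has been the main tool for studying fields around rotating black holes. The method produces particular solutions, and one has to know whether they account for all the others. For a tensor equation this is a real issue, because an Ansatz with the right number of separation constants may still miss entire polarizations.

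Let $\mathrm{Ric}=\Lambda g$. We study the linearized Einstein equations
$$\delta\mathrm{Ric}(\gamma)=\Lambda\gamma \tag{1}$$
and the spin-2 equations of mass $m$,
$$\Delta\gamma=E\gamma,\qquad \nabla^a\gamma_{ab}=0,\qquad \gamma^a{}_a=0,\qquad E=m^2-2\Lambda. \tag{2}$$
Here $\Delta\gamma_{ab}=\nabla^2\gamma_{ab}+2R_{acbd}\gamma^{cd}-2\Lambda\gamma_{ab}$, and $\Delta V=\nabla^2V-\Lambda V$ for covectors. The gauge fields $(\mathcal KV)_{ab}=\nabla_aV_b+\nabla_bV_a$ solve (1), and $\Delta\mathcal K=\mathcal K\Delta$. Solutions of (2) with $m=0$ also solve (1).

Write $D=2n+\varepsilon\ge4$ with $\varepsilon\in\{0,1\}$. In complex canonical coordinates $x_1,\dots,x_n,\psi_0,\dots,\psi_{n-1+\varepsilon}$, the Kerr–NUT–(A)dS metric is
$$g^{-1}=\sum_{\alpha=1}^n\frac{-X_\alpha\,\partial_{x_\alpha}^2+X_\alpha^{-1}\,\widehat W(x_\alpha)^2}{x_\alpha^{\varepsilon}\prod_{\beta\ne\alpha}(x_\alpha^2-x_\beta^2)}+\varepsilon\,\frac{(-1)^n\,\partial_{\psi_n}^2}{c\,x_1^2\cdots x_n^2}, \tag{3}$$
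where
$$\widehat W(z)=\sum_{j=0}^{n-1+\varepsilon}z^{D-2-2j}\partial_{\psi_j},\qquad X_\alpha=P(x_\alpha)+b_\alpha x_\alpha,\qquad P(z)=\sum_{j=0}^{n+\varepsilon}P_jz^{D-2j}.$$
For odd $D$ we have $c=P_{n+1}\ne0$. The constants $b_\alpha$ are the mass and NUT parameters. Our $x_\alpha$ differ from the customary ones by a factor $i$.

We use two known facts [3, 4]. The metric (3) is Einstein with $\Lambda=(D-1)P_0$. It also carries a 2-form $h$, the principal tensor, which is invariant under the Killing field $\xi=\partial_{\psi_0}$, is diagonal in the frame (5) below, and satisfies
$$\nabla_ch_{ab}=g_{ca}\xi_b-g_{cb}\xi_a. \tag{4}$$

A point is called *regular* if the $x_\alpha^2$ are distinct and nonzero and all $X_\alpha\ne0$. The Lorentzian real forms of (3) include the Myers–Perry–(A)dS black holes whose rotation parameters have distinct nonzero squares.

The scalar equation on (3) was separated by Frolov, Krtouš and Kubizňák (see [4]). Lunin [5] separated the Maxwell equations by applying the resolvent of $h$ to a gradient. Frolov, Krtouš, Kubizňák and Santos [6] extended this to the Proca equation and asked which polarizations the Ansatz captures.

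For gravity, Kodama and Ishibashi [7] treated static black holes, and Lunin [8] obtained several polarizations when a rotation parameter vanishes. Separation on rotating backgrounds was recently achieved by Santos [9] for a sector of the singly spinning black hole, by Zhao and Lyu [10], and in [11] for Myers–Perry–(A)dS black holes of arbitrary dimension. Dias and Santos [12] separated the massive equation on Kerr; see also Gray, Skoupý and Witzany [13]. For the Kerr metric, results related to completeness go back to Wald [14]. We know of no completeness theorem for general rotation in $D\ge5$.

Such a theorem is the main result of this paper (Theorem 2). Its proof needs the separated solutions in a form suited to asymptotic analysis, so we derive them, allowing arbitrary mass and NUT parameters (Theorem 1). We claim no priority for the existence of separated solutions in the cases treated in [9]–[13]. We do not use those papers and have not compared our formulas with theirs.

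Section II carries out the separation. Section III proves completeness. Section IV describes the limits of the results.

## II. Separation of variables in the spin-2 equation

Let the indices $a,b$ run over $\pm1,\dots,\pm n$, and also over $0$ if $D$ is odd. Frame indices are not summed unless this is indicated or they form a tensor contraction. Put
$$\lambda_{\pm\alpha}=\pm x_\alpha,\qquad\lambda_0=0,\qquad\chi(z)=\prod_a(z-\lambda_a).$$
We work near a regular point. A *germ* is a function of $z$ given on small disjoint discs around the $\lambda_a$, possibly by different formulas on different discs. We write
$$\bar f(z)=f(-z),\qquad F^*=(-1)^D\bar F,\qquad f[z,\lambda]=\frac{f(z)-f(\lambda)}{z-\lambda}.$$

The germ $X$ equals $P+b_\alpha z$ near $x_\alpha$, equals $P$ near $0$, and satisfies $X^*=X$. Thus $X'-X/z=P'-P/z$ on every disc. This is why the parameters $b_\alpha$ will drop out of the compatibility condition.

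Choose $\xi_a$ with $\xi_a\xi_{-a}=\operatorname{Res}_{\lambda_a}zX/\chi$, and set
$$e_a=\xi_a\big((\widehat W/X)(\lambda_a)-\partial/\partial\lambda_a\big), \tag{5}$$
omitting the last term for $a=0$. In this frame $g_{ab}=\delta_{a,-b}$, the components of $\xi$ are $\xi_a$, and $(hV)_a=h_a{}^bV_b=\lambda_aV_a$. On tensors, $h$ acts as a derivation: $(h\gamma)_{ab}=(\lambda_a+\lambda_b)\gamma_{ab}$.

For a germ $F$ and a fixed index $b$, put $\lambda=\lambda_b$ and
$$\langle F\rangle=\sum_a\operatorname*{Res}_{z=\lambda_a}\frac{zF}{\chi},\qquad \mathsf TF=\Big\langle\frac F{z-\lambda}\Big\rangle .$$
Reflection and integration by parts give
$$\langle F^*\rangle=\langle F\rangle,\qquad\Big\langle\frac F{z+\lambda}\Big\rangle=-\mathsf TF^*,\qquad\langle F\chi'/\chi\rangle=\langle F'+F/z\rangle. \tag{6}$$
Let $F$ be a single Laurent polynomial, with at most a simple pole at $0$ if $D$ is even. The residue at infinity gives
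$$\langle F\rangle=[z^{D-2}]F\quad(\deg F\le D-2),\qquad \mathsf TF=[z^{D-1}]F\quad(\deg F\le D-1). \tag{7}$$

Consider the product
$$Z=e^{\sum W_j\psi_j}\prod_\alpha\varphi_\alpha(x_\alpha),\qquad W(z)=\sum_jW_jz^{D-2-2j}.$$
Let $\varphi$ be the even germ equal to $\varphi_\alpha$ near $x_\alpha$ and to $1$ near $0$. We work away from its zeros and put
$$y=W/X-\varphi'/\varphi,\qquad \delta f=(Xf)'+X\bar yf .$$
Then $\nabla_aZ=\xi_ay(\lambda_a)Z$ and $X(y+\bar y)=2W$. A subscript $\lambda$ will denote the value of a germ at $\lambda$.

**Lemma 1** *For a holomorphic germ $f$,*
$$\nabla_a\big(Zf(h)\xi\big)_b=Z\big\{\xi_a\xi_b\big(y(\lambda_a)f_\lambda-f[\lambda_a,\lambda]\big)+g_{ab}\mathsf T(Xf)\big\}, \tag{8}$$
$$\operatorname{div}\big(Zf(h)\xi\big)=Z\langle\delta f\rangle. \tag{9}$$
*If $M_{ab}=Z\{\xi_a\xi_bG(\lambda_a,\lambda_b)+g_{ab}\mathsf TF\}$ with $G$ holomorphic, then*
$$\frac{\nabla^aM_{ab}}{Z\xi_b}=\langle\delta_zG(z,\lambda)\rangle+\mathsf T\Big[X\big(G(\lambda,z)+G(-z,\lambda)-G(-z,z)\big)+y_\lambda F-F'+\frac{F^*}z\Big]. \tag{10}$$

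**Proof.** Let $\mathsf R=(z-h)^{-1}$ and $\mathsf R_a=(z-\lambda_a)^{-1}$. By (4) and (5),
$$(\nabla_c\mathsf R)_b{}^d=\mathsf R_b\mathsf R_d\,(g_{cb}\xi^d-\delta_c^d\xi_b),\qquad\nabla_b\log\chi=\xi_b(\mathsf R_b-\mathsf R_{-b}). \tag{11}$$
Since $\mathcal L_\xi h=\nabla_\xi h=0$, the skew tensor $\nabla\xi$ commutes with $h$ and is therefore diagonal. Differentiating $\xi\cdot\xi=\langle X\rangle$ by means of (11) and (6) gives $\nabla_a\xi_b=g_{ab}\mathsf TX$.

Cauchy's formula gives $\nabla f(h)$ on replacing $\mathsf R_b\mathsf R_d$ in (11) by $f[\lambda_b,\lambda_d]$. This proves (8). The trace of (8) is
$$Z\big\langle X\bar yf-X(f-\bar f)/(2z)+Xf\chi'/\chi\big\rangle,$$
which equals (9) by (6).

For the terms of (10) containing $G$, it suffices by Taylor expansion to take $G=f_1(z)f_2(\lambda)$. They then follow from the product rule, using (9) for $f_1$ and (8) with $Z=1$ for $f_2$.

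Finally, by (11) and (6), the divergence of $g_{ab}\mathsf TF$ is
$$\xi_b\big\langle F\mathsf R_b(2\mathsf R_{-b}-\mathsf R_b-\chi'/\chi)\big\rangle=\xi_b\big\langle2F\mathsf R_b\mathsf R_{-b}-(F'+F/z)\mathsf R_b\big\rangle.$$
Since $2\mathsf R_b\mathsf R_{-b}=(\mathsf R_b+\mathsf R_{-b})/z$, this is $\xi_b\mathsf T(F^*/z-F')$. Differentiating $Z$ adds the term $y_\lambda F$. ▷

We look for $\gamma$ in the form $(\mu-h)^{-1}\mathcal KV$, the spin-2 analogue of the Ansatz of [5, 6]. Fix constants $\mu\ne0$ and $\nu^2$, and put
$$t=z-\mu/2,\qquad s=\lambda-\mu/2,\qquad\kappa=t^2-\nu^2 .$$
Assuming $\kappa(\lambda_a)\ne0$ for all $a$, define
$$v=\frac{ty+1}\kappa,\qquad F=\frac{X(v-\bar v)}\mu,\qquad J=X(v+\bar v),$$
$$G(z,\lambda)=\frac{(\nu^2-ts)\,vv_\lambda+(tv)[z,\lambda]}{ts}. \tag{12}$$
Substitution of $\nu^2v=t^2v-ty-1$, together with the symmetry of $G$, gives
$$sG=(z-\lambda)vv_\lambda-yv_\lambda+v[z,\lambda],\qquad tG=(\lambda-z)vv_\lambda-y_\lambda v+v[z,\lambda]. \tag{13}$$
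In particular, $G$ has no poles. The Ansatz is
$$V=Zv(h)\xi,\qquad\gamma_{ab}=Z\big\{\xi_a\xi_bG(\lambda_a,\lambda_b)+g_{ab}\mathsf TF\big\}. \tag{14}$$
Adding the two formulas (13) and using (8) and (6), we obtain
$$(\mu-h)\gamma=\mathcal KV. \tag{15}$$

Let $C=\sum_{j=0}^{n-1+\varepsilon}C_jz^{D-2-2j}$ with $C_0=E$. We impose three conditions.

1. Each $\varphi_\alpha$ solves the linear second-order equation
$$(X\varphi')'+\Big(C-\frac{W^2}X\Big)\varphi+2X\left(\frac{(1+tW/X)\varphi-t\varphi'}{\kappa}+\frac{(1+\bar tW/X)\varphi+\bar t\varphi'}{\bar\kappa}\right)=0. \tag{16}$$

2. If $D$ is odd, $C_n=W_n^2/c-4c\,v(0)$.

3. The quadratic $\kappa$ divides the polynomial $z^{1+\varepsilon}B$, where
$$B=t(C+W')+\Big(2+\frac\mu{2z}-\frac{2z}\mu\Big)W+P'-\frac Pz. \tag{17}$$

By condition 3, $H=B/\kappa$ is a Laurent polynomial of degree at most $D-3$ to which (7) applies. Equation (16) says that
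$$\delta y=C+W'+2J. \tag{18}$$
For odd $D$, condition 2 says that (18) holds near $z=0$ up to $O(z)$. Such errors contribute to neither $\langle\cdot\rangle$ nor $\mathsf T$, so we ignore them.

Apply $\delta$ to $\kappa v=ty+1$ and use (18). This gives
$$\kappa\,\delta v=t(C+W')+2tX\bar v+2W+X'.$$
On the other hand, $\bar\kappa-\kappa=2\mu z$ implies
$$\kappa\Big(F+\frac J{2z}\Big)=-\frac{\kappa X(\bar tv+t\bar v)}{\mu z}=2tX\bar v+\frac Xz-\frac{2t\bar tW}{\mu z}.$$
The difference of the right-hand sides is $B$. Hence
$$\delta v=H+F+J/(2z),\qquad(\delta v)^*=H^*-F-J/(2z). \tag{19}$$
We now verify (2) in four steps.

**1. The trace.** By (9), (19), (6) and (7), $\operatorname{div}V=Z\langle H\rangle=0$. Taking the trace of (15) gives $\gamma^a{}_a=0$.

**2. The equation for $V$.** Since $\operatorname{div}V=0$, we have $\Delta V_b=\nabla^a(\nabla_aV_b-\nabla_bV_a)$. By (8), formula (10) applies with the pair $(yv_\lambda-y_\lambda v,\,J)$ in place of $(G,F)$. By (19),
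$$X(y\bar v-\bar yv)-J'+J/z=(\delta v)^*-\delta v+J/z=H^*-H-2F.$$
Since $\mathsf TH=\mathsf TH^*=0$, it follows that
$$\frac{\Delta V_b}{Z\xi_b}=v_\lambda\langle\delta y\rangle+\mathsf T\big[2Xvy_\lambda+X(\bar y-y)v_\lambda-2F\big].$$
Subtracting the two formulas (13), we also find
$$\frac{2\xi^a\gamma_{ab}}{Z\xi_b}=2\mathsf T\big[X(t-s)G+F\big]=-4v_\lambda\langle Xv\rangle+\mathsf T\big[2Xyv_\lambda-2Xvy_\lambda+2F\big].$$
The sum of these expressions is $v_\lambda(\langle C+W'\rangle+2\mathsf TW)=Ev_\lambda$. Thus
$$\Delta V+2\gamma(\xi,\cdot)=EV. \tag{20}$$

**3. The divergence.** Apply (10) to $\gamma$, noting that $F^*=-F$. By (13) and (19),
$$XG(-z,z)+F'+F/z=\big(\delta v+(\delta v)^*\big)/\mu=(H+H^*)/\mu,$$
which $\mathsf T$ annihilates. With $d=z-\lambda$, we are left with
$$\frac{s\,\nabla^a\gamma_{ab}}{Z\xi_b}=\mathsf T\big[\delta_z(d\,sG)+X\,sG(-z,\lambda)+sy_\lambda F\big].$$
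The three terms are
$$\begin{aligned}
\delta_z(d\,sG)&=\delta v+v_\lambda\big(d^2\delta v+2dXv-d\,\delta y-2W-X'\big),\\
X\,sG(-z,\lambda)&=-v_\lambda X\big((2z-d)\bar v+\bar y\big)-X(\bar v-v_\lambda)/(z+\lambda),\\
sy_\lambda F&=v_\lambda(\kappa-2td+d^2)F-F.
\end{aligned}$$
By (6), the last fraction in the second line may be replaced under $\mathsf T$ by $(J/2-Xv_\lambda)/z$. The terms without $v_\lambda$ then add up to $H$ and contribute nothing.

Using $\kappa F=2tW/\mu+X\bar y+2zX\bar v$, we find that the coefficient of $v_\lambda$ is
$$\mathsf T\Big[\frac{2tW}\mu-2W-X'+\frac Xz\Big]+\big\langle2Xv+X\bar v-\delta y-2tF+d(\delta v+F)\big\rangle .$$
By (7), the first summand is $2W_0/\mu-\Lambda$. By (6), (18) and (19), the second is
$$\tfrac32\langle J\rangle-\big(E+2\langle J\rangle\big)-2\langle zF\rangle+\big(\langle zH\rangle+2\langle zF\rangle+\tfrac12\langle J\rangle\big)=\langle zH\rangle-E.$$
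Since $\langle zH\rangle=[z^{D-1}]B=E-2W_0/\mu+\Lambda$, the total is zero. As $s\ne0$ on a dense set, $\nabla^a\gamma_{ab}=0$.

**4. The wave equation.** The Ricci identity applied to (4) gives, up to an overall sign,
$$(\lambda_a+\lambda_b)R_{dcab}=g_{ca}\nabla_d\xi_b-g_{cb}\nabla_d\xi_a-g_{da}\nabla_c\xi_b+g_{db}\nabla_c\xi_a .$$
The right-hand side changes sign when the pairs $dc$ and $ab$ are exchanged. Hence $h$, acting as a derivation, annihilates the curvature tensor. It therefore commutes with the curvature term of $\Delta$.

For divergence-free $\gamma$, equation (4) now gives $\Delta(h\gamma)-h\Delta\gamma=2\mathcal K(\gamma(\xi,\cdot))$. Applying $\Delta-E$ to (15) and using (20), we get
$$(\mu-h)(\Delta-E)\gamma=\mathcal K\big(\Delta V+2\gamma(\xi,\cdot)-EV\big)=0.$$
The operator $\mu-h$ is invertible on a dense set, so $\Delta\gamma=E\gamma$. The four steps establish our first result.

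**Theorem 1** *For every $D\ge4$, every metric (3) and every mass $m$, the tensor (14) solves (2) whenever conditions 1–3 hold.*

We call these tensors *separated solutions*. Condition 3 consists of two algebraic equations for $\mu$ and $\nu^2$. The $D-1$ constants $W_0,\dots,W_{n-1+\varepsilon},C_1,\dots,C_{n-1}$ are the separation constants.

For example, the Kerr metric has $x_1=r$, $x_2=ia\cos\theta$, $P=-z^2-a^2$, $b_1=2M$ and $b_2=0$. Condition 3 then requires $\kappa$ to divide the quartic
$$z\Big(z-\frac\mu2\Big)(m^2z^2+2W_0z+C_1)+\Big(2z+\frac\mu2-\frac{2z^2}\mu\Big)(W_0z^2+W_1)+a^2-z^2 .$$

## III. Completeness of the separated solutions

From now on $m=0$. The proof has three parts. We find all polarizations at high frequency, prove an estimate that converts such leading-order information into exponential smallness, and apply it to the Cauchy problem.

**1. Polarizations.**

For a complex null covector $p$, put
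$$\beta(z)=p\cdot(z-h)^{-1}p,\qquad\Gamma=\chi\beta,\qquad w(z)=p\big(\widehat W(z)\big),\qquad w_0=\xi\cdot p .$$
Then $\Gamma$ is a polynomial of parity $(-1)^{D+1}$ and degree at most $D-3$. Its coefficient of $z^{D-3}$ is $\Gamma_0=-hp\cdot hp$. We call $p$ *good* if

- $p(\partial_{x_\alpha})\ne0$ for all $\alpha$;
- $\Gamma$ has $D-3$ simple roots $\sigma$, none equal to any $\lambda_a$;
- $\Gamma'$ has $n-2$ distinct pairs of opposite nonzero roots, none equal to any $\lambda_a$ or to a zero of $w$;
- $w_0\ne0$ and $(D-1)(D-2)w_0^2\ne\Lambda\Gamma_0$.

The residues of $\beta$ are $p_ap_{-a}$, so $\Gamma$ can be any polynomial of the stated parity and degree. Rescaling $p_\alpha$ and $p_{-\alpha}$ by reciprocal factors fixes $\Gamma$ and varies the numbers $w(x_\alpha)$ independently. Hence the good covectors at a regular point form a nonempty Zariski open subset of the null cone.

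**Lemma 2** *Let $p_0$ be good at a regular point $o$. There are symmetric tensors $A_1,\dots,A_{D(D-3)/2}$ at $o$ with the following properties.*

*(a) Their restrictions to $p_0^\perp$ descend to $p_0^\perp/p_0$. Together with $g$, they span the symmetric forms on this space.*

*(b) Fix $j$. For each complex null covector $p$ at a point $q$, with $(q,p)$ near $(o,p_0)$, and each large $k$, some constant multiple of a separated solution plus a gauge field has the form $e^{kS}A$. Here $S(q)=0$ and $dS(q)=p$. All these objects are holomorphic on a fixed complex neighbourhood of $o$, on which $S$ and $A$ are uniformly bounded. Moreover, $A(x)\to A_j$ as $(x,q,p,k)\to(o,o,p_0,\infty)$.*

**Proof.** Put $\omega^\sigma=(\sigma-h)^{-1}p$. Then $\omega^\sigma$ is orthogonal to $p$ and to $hp$. By the resolvent identity, $\omega^\sigma\cdot\omega^{\sigma'}$ vanishes if $\sigma+\sigma'\ne0$, and equals $\beta'(\sigma)\ne0$ if $\sigma'=-\sigma$. Thus $hp$ and the $\omega^\sigma$ form a basis of $p^\perp/p$.

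We take
$$W=kw,\qquad C=-2\Lambda z^{D-2}+k^2\Gamma/z-4\varepsilon c\,v(0)/z,$$
so that condition 2 holds. We solve condition 3 in four regimes. Each time we rescale its two equations and find an isolated solution of the limiting system. Isolated zeros of holomorphic maps $\mathbb C^2\to\mathbb C^2$ persist under small perturbations, so exact solutions exist nearby.

In every regime, $1/\kappa$ and $t/\kappa$ are bounded near the $\lambda_a$. Equation (16) therefore has the form
$$\varphi''+O(1)\varphi'=\big(k^2\Pi+O(k)\big)\varphi,\qquad\Pi=\frac{w^2}{X^2}-\frac\Gamma{zX},$$
and $\Pi(x_\alpha)=p(\partial_{x_\alpha})^2\ne0$ at $q$. Remove the first-derivative term and apply the Liouville–Green theorem [15, Ch. 6]. It applies on a fixed small disc, because the image of that disc in the Liouville variable is convex. We obtain a zero-free solution with $\varphi'/\varphi=k\sqrt\Pi+O(1)$ uniformly, for either branch of the root.

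Choosing the branches to match $p$ and normalizing, we get $Z=\exp(kS+O(|x-q|))$. It remains to compute the amplitudes.

**Case 1.** Let $\sigma+\sigma'\ne0$, allowing $\sigma=\sigma'$. For $\mu$ bounded and bounded away from $0$, we have $k^{-2}zB\to t\Gamma$. The limiting condition has the solution
$$\mu=\sigma+\sigma',\qquad\kappa=(z-\sigma)(z-\sigma').$$
It is isolated. If $\sigma\ne\sigma'$, a nearby divisor must have the same roots. If $\sigma=\sigma'$, its roots must be $\sigma$ and $\mu/2$, and their sum is $\mu$ only for $\mu=2\sigma$.

Here $\mathsf TF=O(k)$. By (12), using the maximum principle across $ts=0$,
$$\gamma/(k^2Z)\to-\tfrac12(\omega^\sigma\otimes\omega^{\sigma'}+\omega^{\sigma'}\otimes\omega^\sigma).$$

**Case 2.** Let $\mu=\tilde\mu/k$ and $f=\Gamma-2zw/\tilde\mu$. Expanding (17) gives
$$B(\mu/2+z)=k^2f+\tfrac12k\tilde\mu\,(\Gamma'-f/z)+O(1).$$
The two displayed terms have opposite parity. The equations $B(\mu/2\pm\nu)=0$ therefore tend to $f(\nu)=\Gamma'(\nu)=0$. This gives $n-2$ isolated solutions, with $\tilde\mu=2\nu w(\nu)/\Gamma(\nu)$.

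Now $F/k^2\to2zw/(\tilde\mu\kappa)$, and we compute $\mathsf TF$ from the residues at $\pm\nu$. We find that $\gamma/(k^2Z)$ tends to the symmetric part of $-\mathsf A$, where
$$\mathsf A\omega=\beta(\nu)(\nu-h)^{-1}\omega-\big(p\cdot(\nu-h)^{-1}\omega\big)(\nu-h)^{-1}p .$$
We have $\mathsf Ap=0$, and $\mathsf A(\nu-h)\omega=\beta(\nu)\omega$ for $\omega\perp p$. Hence $\mathsf Ahp=-\beta(\nu)p$ and $\mathsf A\omega^\sigma=\beta(\nu)\omega^\sigma/(\nu-\sigma)$. On $p^\perp/p$, the limiting form thus annihilates $hp$, and its value on $(\omega^\sigma,\omega^{\sigma'})$ is
$$-\frac{\nu\beta(\nu)}{\nu^2-\sigma^2}\;\omega^\sigma\cdot\omega^{\sigma'},\qquad\nu\beta(\nu)\ne0. \tag{21}$$

In the remaining cases $\mu=k\hat\mu$. Then $k^{1-D}\hat z^{4-D}B(k\hat z)$ tends to
$$\hat B(\hat z)=-\Big(\Lambda+\frac{2w_0}{\hat\mu}\Big)\hat z^3+(\Lambda\hat\mu+Dw_0)\hat z^2+\Big(\Gamma_0-\frac{D-3}2w_0\hat\mu\Big)\hat z-\frac{\Gamma_0\hat\mu}2 .$$

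**Case 3.** Let $\kappa=(z-\mu_1)(z-\mu+\mu_1)$ with $\mu_1$ bounded. The limiting equations are
$$\Gamma(\mu_1)=0,\qquad \hat B(\hat\mu)=\tfrac12\hat\mu\big((D-1)w_0\hat\mu+\Gamma_0\big)=0.$$
For each $\sigma$ they have an isolated solution with $\mu_1=\sigma$ and $\hat\mu\ne0$.

Here $V/(kZ)\to-\omega^\sigma/2$. By (15), $\mu^2\gamma-\mu\mathcal KV=\mu h\gamma$. Divided by $k^2Z$, this tensor converges. On $p^\perp$ its limit is
$$-\tfrac12(hp\otimes\omega^\sigma+\omega^\sigma\otimes hp).$$

**Case 4.** Let $\kappa=z^2-\mu z+k^2\hat\kappa$. In the limit, $\hat z^2-\hat\mu\hat z+\hat\kappa$ must divide $\hat B$. Comparing coefficients gives the unique solution
$$\hat\mu=-\frac{2(D-3)\Gamma_0w_0}{(D-1)(D-2)w_0^2-\Lambda\Gamma_0},\qquad\hat\kappa=-\frac{\Gamma_0\hat\mu}{2(D-2)w_0}.$$
Multiply $V$ and $\gamma$ by $-2k^2\hat\kappa/\mu$. Then
$$V=\nabla Z+k^{-1}\Big(\frac{\hat\mu}{\hat\kappa}-\frac2{\hat\mu}\Big)h\nabla Z+O(k^{-1})Z,\qquad\frac{\gamma}{kZ}\to\frac{2\,p\otimes p}{\hat\mu}.$$
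From (15) and (4) we obtain the exact identity
$$\begin{aligned}\big(\mu^2\gamma-\mathcal K(\mu V+2hV)\big)_{ab}={}&(\lambda_a+\lambda_b)^2\gamma_{ab}+(\lambda_a-\lambda_b)(\nabla_aV_b-\nabla_bV_a)\\&-4g_{ab}\,\xi\cdot V+2(\xi_aV_b+\xi_bV_a).\end{aligned}$$
Divided by $kZ$, the right-hand side converges. On $p^\perp$ its limit is
$$\frac{2\hat\mu}{\hat\kappa}\,hp\otimes hp-4w_0g=4w_0\Big((D-2)\frac{hp\otimes hp}{hp\cdot hp}-g\Big).$$

The four cases give $D(D-3)/2$ tensors in all. Together with $g$, Cases 1, 3 and 4 give every symmetric product of basis vectors except those of $\omega^\sigma$ with $\omega^{-\sigma}$. These exceptions correspond to the $n-1$ distinct values of $\sigma^2$. On those values, the constant function and the $n-2$ functions $1/(\nu^2-\sigma^2)$ are linearly independent. So $g$ and the forms (21) supply the missing products. ▷

**2. An exponential estimate.**

The next lemma uses Bargmann's reproducing kernel [16]. It plays the role that analytic microlocal regularity [17] plays in support theorems such as [18]. From here on, a bar denotes complex conjugation, and functionals act on matrices column by column.

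**Lemma 3** *Let $\ell$ be a linear functional on $\mathbb C^N$-valued functions holomorphic on the ball $|u|\le2r$ in $\mathbb C^d$, with $|\ell(f)|\le M_1\sup_{|u|\le r/4}|f|$. Let $\tau>0$. Suppose that for each $|q|\le r$ there is a holomorphic $N\times N$ matrix $\Theta_q$ on $|u|\le 2r$ with*
$$\|e^{-\tau\bar q\cdot u}\Theta_q(u)-I\|\le\tfrac12\,4^{-d}e^{\tau|u-q|^2/4},\qquad|\ell(\Theta_q)|\le M_2e^{\tau|q|^2/2}. \tag{22}$$
*Then, for all $q\in\mathbb C^d$ and a constant $c_d$ depending only on $d$,*
$$|\ell(e^{\tau\bar q\cdot u}I)|\le\big(2M_2+c_dM_1e^{-\tau r^2/8}\big)e^{\tau|q|^2/2}.$$

**Proof.** Let $M$ be the supremum over $q$ of $|\ell(e^{\tau\bar q\cdot u}I)|e^{-\tau|q|^2/2}$. For $|q|\ge r$ this quantity is at most $M_1e^{-\tau r^2/4}$. In particular, $M$ is finite.

For $|q|\le r$, put $f=\Theta_q-e^{\tau\bar q\cdot u}I$. By (22),
$$\|f(z)\|\le\tfrac12\,4^{-d}e^{\tau(|q|^2+|z|^2)/2-\tau|z-q|^2/4}.$$
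For $|u|\le r/4$ we claim that
$$f(u)=\Big(\frac\tau\pi\Big)^d\int_{|z|<2r}e^{\tau\bar z\cdot(u-z)}f(z)\,d^{2d}z+O\big(e^{\tau|q|^2/2-\tau r^2/8}\big).$$
Indeed, the integrand is a holomorphic function of $z$ times $e^{-\tau|z-u|^2}$. By the mean value property, the ball $|z-u|<r$ contributes $f(u)(1+O(e^{-\tau r^2/2}))$. Outside that ball we use the bound $e^{\tau(|q|^2+|u|^2-|z-u|^2)/2}$ for the integrand.

Applying $\ell$ and using $(\tau/\pi)^d\int e^{-\tau|z-q|^2/4}\,d^{2d}z=4^d$, we get
$$|\ell(f)|\,e^{-\tau|q|^2/2}\le M/2+O(M_1e^{-\tau r^2/8}).$$
Hence $M\le M_2+M/2+O(M_1e^{-\tau r^2/8})$. ▷

**3. The Cauchy problem.**

Let $o$ be a regular point of a Lorentzian real form of (3). The real null cone is Zariski dense in the complex one, so it contains two non-proportional good covectors $p^\pm$.

After rescaling them, we may choose an analytic spacelike hypersurface $\Sigma$ through $o$, with unit normal $\mathbf n$ and coordinates $u=(u_1,\dots,u_{D-1})$ orthonormal at $o$, such that $p^\pm=-du_1\pm\mathbf n$ at $o$. We construct $\Sigma$ so that the $u_1$-lines are unit-speed spacetime geodesics. Its second fundamental form $K$ then has $K_{11}=0$. The indices $2,\dots,D-1$ are called transverse.

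The *data* of a perturbation are the induced variations $f=(\dot g,\dot K)$ of the two fundamental forms of $\Sigma$. We use the following standard facts [19, 20].

- Data of solutions of (1) satisfy the linearized constraints $\Phi f=0$. Conversely, smooth data with $\Phi f=0$ determine a solution on the domain of dependence, uniquely up to gauge. This solution can be chosen to depend linearly and continuously on $f$, by using harmonic gauge.
- The data $\Psi\zeta$ of $\mathcal K\zeta$ depend only on $\zeta|_\Sigma=N\mathbf n+Y$. They are
$$\dot g_{ij}=\nabla_iY_j+\nabla_jY_i+2NK_{ij},\qquad\dot K_{ij}=\nabla_i\nabla_jN+(\mathcal L_YK)_{ij}+NT_{ij}, \tag{23}$$
where $T$ is a background tensor and $\nabla$ is the connection of $\Sigma$.
- The canonical symplectic form $\Omega$ satisfies $\Omega(\Psi\zeta,f)=\int_\Sigma\zeta\cdot\Phi f$ for compactly supported $\zeta$. Up to terms containing only $\dot g$ and $\dot g'$, its density is the nondegenerate form
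$$\Omega_0(f,f')=(\dot K-g\operatorname{tr}\dot K)\cdot\dot g'-(\dot K'-g\operatorname{tr}\dot K')\cdot\dot g .$$

Let $\mathcal B=\{|u|<\rho/8\}$, where $\rho$ will be fixed below. Every continuous functional on smooth data on $\mathcal B$ has the form $\Omega(U,\cdot)$, with $U$ a distribution compactly supported in $\mathcal B$. Suppose that it annihilates the data of all gauge fields and of the separated solutions of Lemma 2 for $p^\pm$. We show that it annihilates every $f$ with $\Phi f=0$.

*Gauge fixing.* We solve for a distribution $\zeta$ such that $\Psi\zeta$ and $U$ have the same components $\dot g_{1j}$ and $\dot K_{11}$. By our choice of $\Sigma$, the equation for $\dot g_{11}$ prescribes $\partial_1Y_1$. Once $Y_1$ is known, the remaining equations form a linear ordinary differential system in $u_1$ for $N,Y_2,\dots,Y_{D-1}$.

Take the solution that vanishes for $u_1<-\rho/8$. It is supported in the half-tube swept out by $\mathcal B$ in the positive $u_1$-direction. Let $\vartheta(u_1)$ be a smooth cutoff equal to $1$ for $u_1\le\rho$ and to $0$ for $u_1\ge2\rho$, and put
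$$\widetilde U=U-\Psi(\vartheta\zeta).$$
Then $\widetilde U$ is supported in $|u|\le3\rho$ and annihilates the same solutions as $U$. Its components $\dot g_{1j}$ and $\dot K_{11}$ vanish for $u_1<\rho$.

*Test data.* Put $\tau=Lk$, where $L$ is a constant to be chosen, and define
$$\mathsf D_k(\dot g,\dot K)=(\dot g,k\dot K),\qquad\ell_k(f)=\Omega(\widetilde U,e^{-ku_1}\mathsf D_kf).$$
For complex $|q|\le r$, let $\eta=-du_1+L\bar q\cdot du$. We use three groups of holomorphic test data.

1. The $D(D-3)$ data of the solutions of Lemma 2, multiplied by $e^{k\eta\cdot q}$. We use the two null covectors at $q$ near $p^\pm$ whose restriction to $\Sigma$ is $\eta$.
2. The $D$ gauge data $k^{-1}\Psi(e^{k\eta\cdot u}\zeta_0)$, with $\zeta_0$ running over $\mathbf n,\partial_1,\dots,\partial_{D-1}$.
3. The $D$ data that are $\Omega$-dual to the functionals $k\int\dot g_{1j}e^{k\eta\cdot u}du$ and $\int\dot K_{11}e^{k\eta\cdot u}du$.

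Each has the form $e^{k\eta\cdot u+O(k|u-q|^2)}\mathsf D_k\mathbf f$. The amplitude $\mathbf f$ tends to a constant vector as $(u,q,L\bar q,1/k)\to0$.

These $D(D-1)$ limiting vectors form a basis. To see this, let $(\dot g,\dot K)$ be $\Omega_0$-orthogonal to all of them. Group 3 gives $\dot g_{1j}=\dot K_{11}=0$. By (23), group 2 then gives $\dot K_{1j}=0$ and $\operatorname{tr}\dot g=\operatorname{tr}\dot K=0$. So both tensors are transverse and trace-free. Finally, group 1 and Lemma 2(a) give $\dot K\pm\dot g/2=0$ for both signs.

Form the matrix whose columns are the test data. Multiply it on the left by $e^{ku_1}\mathsf D_k^{-1}$ and on the right by the inverse of the matrix of limiting vectors. Call the result $\Theta_q$. For large $L$,
$$\big|e^{O(k|u-q|^2)}-1\big|=O(L^{-1})\,e^{\tau|u-q|^2/4}.$$
The first inequality in (22) therefore holds if we take $L$ large, then $r$ small, and then $k$ large. We now fix $\rho\le\min(r/16,\,1/(32L))$. None of these choices depends on $U$.

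*Vanishing of $\widetilde U$.* Groups 1 and 2 pair to zero with $\widetilde U$. Group 3 sees only the region $u_1\ge\rho$, $|u|\le3\rho$. Since $|e^{\tau\bar q\cdot u}|\le e^{\tau(|q|^2+|u|^2)/2}$, the second inequality in (22) holds with $M_2=O(e^{-k\rho/2})$.

Suppose that the minimum $a$ of $u_1$ on the support of $\widetilde U$ is less than $\rho/4$. We may take $M_1=O(e^{-k(a-\epsilon)})$ for any $\epsilon>0$. Lemma 3 gives $a'>a$ such that
$$\ell_k(e^{\theta\cdot u}I)=O(e^{-ka'})\qquad\text{uniformly for complex }|\theta|\le1 .$$
Differentiating at $\theta=0$, we see that $\int\widetilde U\,Q(u)e^{-ku_1}du=O(e^{-ka'})$ for every polynomial $Q$. Here $\widetilde U$ is identified with its $\Omega$-dual.

A compactly supported distribution on the line whose Laplace transform has this decay vanishes on $(-\infty,a')$, by the Phragmén–Lindelöf and Paley–Wiener theorems. Apply this to the push-forward of $Q\widetilde U$ to the $u_1$-axis. Since polynomials are dense, $\widetilde U=0$ for $u_1<a'$. This contradicts the definition of $a$. Hence
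$$U=\Psi\zeta\qquad\text{for }u_1<\rho/4 .$$

*Conclusion.* Let $\mathcal B'\subset\mathcal B$ be a closed concentric ball containing the support of $U$. Then $\Psi\zeta=0$ on the connected set $\{u_1<\rho/4\}\setminus\mathcal B'$. There, (23) and its first derivatives express all second derivatives of $(N,Y)$ linearly through lower ones. So $\zeta$ is smooth on this set and is determined by its 1-jet at one point. It vanishes for $u_1<-\rho/8$, hence on the whole set.

Restricting $\zeta$ to $\mathcal B$, we have $U=\Psi\zeta$ with $\zeta$ compactly supported. Therefore $\Omega(U,f)=\int\zeta\cdot\Phi f=0$ whenever $\Phi f=0$.

By the Hahn–Banach theorem, the data of separated solutions and gauge fields span a dense subspace of the smooth solutions of $\Phi f=0$ on $\mathcal B$. Passing to the domain of dependence of $\mathcal B$, we obtain the main result.

**Theorem 2** *Every regular point of a Lorentzian Kerr–NUT–(A)dS spacetime of dimension $D\ge4$ has arbitrarily small neighbourhoods $\mathcal D$ with the following property. For each smooth solution $\gamma$ of the linearized Einstein equations (1) on $\mathcal D$, there are finite linear combinations $\gamma_j$ of separated solutions (14) with $m=0$, and smooth covector fields $\zeta_j$, such that*
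$$\gamma_j+\mathcal K\zeta_j\to\gamma\qquad\text{in }C^\infty(\mathcal D).$$

## IV. Concluding Remarks

Theorem 2 shows that the Ansatz (14) misses no polarization and no other local degree of freedom. In particular, a continuous gauge-invariant linear identity holds for all gravitational perturbations on $\mathcal D$ as soon as it holds for the separated ones.

The theorem is local. The separation constants are complex, and no conditions are imposed at the axes, the horizon or infinity. It does not assert completeness of quasinormal modes. Black holes with coinciding or vanishing rotation parameters are singular limits of (3) and are not covered.

For $m\ne0$ we have proved separation only. Completeness in that case would also require the longitudinal polarizations, which we have not analysed.
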